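\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbC{\mathbb C}
\newcommand\bbS{\mathbb S}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cJ{\mathcal J}
\newcommand\cM{\mathcal M}
\newcommand\cU{\mathcal U}
\newcommand\tM{\widetilde{\mathcal M}^0}
\newcommand\hM{\widehat M}
\newcommand\hS{\widehat S}
\newcommand\hF{\widehat F}
\newcommand\fs{\mathfrak s}
\newcommand\fp{\mathfrak p}
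\newcommand\bR{\mathbf R}
\newcommand\IH{\operatorname{IH}}
\newcommand\IC{\operatorname{IC}}
\newcommand\arsinh{\operatorname{arsinh}}

\begin{document}
\title[$L^2$ harmonic forms of QFB metrics]{$L^2$ harmonic forms of arbitrary quasi-fibered boundary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of $L^2$ harmonic forms of every quasi-fibered boundary metric (QFB metric) is finite dimensional, and that the weighted de Rham complex of such a metric is Fredholm for all weights outside $\frac12\bbZ$. This removes all the hypotheses from the finiteness theorem of Kottke and Rochon. Their polynomial decay of $L^2$ harmonic forms does not extend in the same way: we give a six dimensional example where the decay is at best logarithmic. We recover polynomial decay, together with a description of harmonic forms by intersection cohomology, under a Witt condition weaker than theirs. As an application, we deduce the Sen conjecture in every charge from the compactification of the monopole moduli spaces announced by Fritzsch, Kottke and Singer.
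\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The quasi-asymptotically locally Euclidean (QALE) metrics of Joyce \cite{Joyce} are complete metrics whose tangent cone at infinity may have a singular cross-section. Degeratu and Mazzeo \cite{DM} enlarged this class to the quasi-asymptotically conical (QAC) metrics, and Conlon, Degeratu and Rochon \cite{CDR} enlarged it again to the quasi-fibered boundary (QFB) metrics. A QFB metric lives on the interior $X$ of a compact manifold with corners $M$. Each boundary hypersurface $H_i$ of $M$ fibers over a base $S_i$ of dimension $b_i$, with fiber $Z_i$. If $v$ is a total boundary defining function and $r=1/v$, the metric is modelled near $H_i$ on
\[
dr^2+r^2g_{S_i}+g_{Z_i},
\]
where $g_{Z_i}$ is a QFB metric of lower depth. This model is only valid on the part of $Z_i$ within distance $O(r)$ of a base point.

The space $\cH^*(X)$ of $L^2$ harmonic forms was determined in depth one by Hausel, Hunsicker and Mazzeo \cite{HHM}, and for a class of QALE metrics of depth two by Carron \cite{Carron}. In arbitrary depth, the strongest result we know of is the main theorem of Kottke and Rochon \cite[Theorems~2 and 17.5]{KR1}. They construct a parametrix for the Hodge-deRham operator $\eth=d+\delta$ and deduce \cite[Corollaries~3 and 4]{KR1} that
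\begin{enumerate}
\item[(a)] $\cH^*(X)$ is finite dimensional;
\item[(b)] $v^{-\frac12}\eth v^{-\frac12}$ is Fredholm on its maximal domain;
\item[(c)] $\cH^*(X)\subset v^\epsilon L^2$ for some $\epsilon>0$.
\end{enumerate}
For this, the metric has to agree with its models to second order and be suitably rescaled. In addition, the cohomology of the bases $S_i$ and of their links has to vanish in a band of degrees around the middle one. These hypotheses were verified for Hilbert schemes in \cite{KR2} and for properly generic quiver varieties in \cite{DR}, which led to proofs of the Vafa-Witten conjecture in those cases.

We determine what remains of (a), (b) and (c) when nothing is assumed. In all our statements, $g$ is any smooth metric quasi-isometric to a QFB metric, and forms may take values in a flat Hermitian vector bundle.

\begin{Theorem}[\S~\ref{s.harm} below]\label{T1}
The space $\cH^*(X)$ is finite dimensional.
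\end{Theorem}

Statement (b) also holds in general once the operator is corrected by a bounded term of order zero. For $a\in\bbR$, let $A_a$ act on $q$-forms by exterior multiplication with $(a+q+\frac12)dr$.

\begin{Theorem}[Corollary~\ref{c.fred} below]\label{T2}
If $a+\frac{b_i+1}2\notin\bbZ$ for all $i$, for instance if $a\notin\frac12\bbZ$, then
\[
v^{-\frac12}\eth v^{-\frac12}-A_a-A_a^*
\]
is Fredholm from its maximal domain to $L^2$.
\end{Theorem}

One would expect (c) to hold in general too. It does not, and no change of metric within the quasi-isometry class restores it.

\begin{Theorem}[\S~\ref{s.ex} below]\label{T3}
There is a QAC manifold of dimension $6$ and depth $3$ on which every metric quasi-isometric to the given one has an $L^2$ harmonic $3$-form $\omega$ such that
\[
\int_{r>R}|\omega|^2\ge\frac1{\log R}\quad\text{for all large }R.
\]
In particular, $\omega\notin v^\epsilon L^2$ for any $\epsilon>0$.
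\end{Theorem}

So some hypothesis is needed for decay. Let $\hM$ be the stratified space obtained from $M$ by collapsing the boundary fibers, and let $\hS_i\subset\hM$ be the closed stratum given by $S_i$. For $H_j<H_i$, let $\hF_{ji}$ be the link in $\hS_i$ of the stratum given by $S_j$. By Theorem~\ref{T1}, the $L^2$ harmonic forms of the fibers $Z_i$ form a flat vector bundle $\cL_i=\bigoplus_p\cL_i^p$ of finite rank over the interior of $S_i$. We write $\IH^*$ for intersection cohomology of upper middle perversity.

\begin{Theorem}[\S~\ref{s.hodge} below]\label{T4}
Suppose that
\begin{align}
\IH^s(\hF_{ji};\cL_i)&=0\quad\text{whenever }H_j<H_i\text{ and }|2s-\dim\hF_{ji}|\le1,\tag{W}\label{W}\\
\IH^s(\hS_i;\cL_i)&=0\quad\text{whenever }|2s-b_i|=1.\tag{O}\label{O}
\end{align}
Then $\cH^*(X)\subset v^\epsilon L^2$ for some $\epsilon>0$, and $\cH^q(X)\cong\IH^q_{\fp}(\hM)$, where the perversity $\fp$ truncates above degree $q-\frac{b_i+1}2$ along the $i$-th stratum. If all the $b_i$ are even, the decay holds without any assumption.
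\end{Theorem}

By Cheeger's Hodge theory for Witt spaces \cite{Cheeger,ALMP}, the groups in \eqref{W} and \eqref{O} are the $L^2$ kernels of \cite[Assumption~17.2]{KR1}. There they must vanish in the wider ranges $|2s-b_i|\le2$ and, unless $H_i$ is maximal and $H_j$ submaximal, $|2s-\dim\hF_{ji}|\le2$. We also dispense with \cite[Assumption~17.4]{KR1} and with all conditions on the metric. This matters for monopoles, where bases and links of dimension two occur.

\begin{Theorem}[\S~\ref{s.sen} below]\label{T5}
Suppose that the $\operatorname{SU}(2)$ monopole moduli spaces have the QFB structure announced in \cite{FKS} and stated in Assumption~\ref{a.fks}. Then the Sen conjecture holds in every charge $k$.
\end{Theorem}

Hitchin \cite{Hitchin} proved the conjecture of Sen \cite{Sen} outside the middle degree and for $k=2$. Given the same announced structure, the coprime case was obtained in \cite{FKS}, following Segal and Selby \cite{SS}, and the case $k=3$ in \cite{KR2}.

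\begin{Remark}
Theorem~\ref{T5} is conditional, since the construction of the compactification is deferred in \cite{FKS} to a sequel. Also, our method is specific to differential forms. It gives neither the pseudodifferential description of inverses found in \cite{KR1} nor (b) for the uncorrected operator. We do not know whether \eqref{O} is needed for decay once \eqref{W} holds.
\end{Remark}

The proofs use only the quasi-isometry type of the local models. Weighted $L^2$ cohomology and its sheaves were brought to this subject in \cite{HHM}. The closest work to ours is \cite{KR2}, where estimates on a half-line are used, under additional hypotheses, to compute these groups for QFB metrics, to prove that they are finite dimensional and to compare them with intersection cohomology. Our homotopy operators are of the same kind and go back to Cheeger \cite{Cheeger}. We add two things. First, we bound the local cohomology without computing it, uniformly on the truncations $\{r<R\}$. The local bounds are glued by a quantitative form of Wilder's finiteness argument \cite[\S~II.17]{Bredon}, and the uniformity gives access to unweighted $L^2$ forms. Second, under \eqref{W}, we show that the change in the weighted sheaf across a critical weight is a direct sum of intersection complexes. The splitting criterion used for this is a familiar device from the theory of perverse sheaves \cite{BBD}.

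We set up the local models in \S~\ref{s.model} and prove the uniform estimate in \S~\ref{s.weight}. Theorem~\ref{T1} and a criterion for decay are derived in \S~\ref{s.harm}. The counterexample is given in \S~\ref{s.ex}, the Hodge theorem in \S~\ref{s.hodge} and the application to monopoles in \S~\ref{s.sen}.

\numberwithin{equation}{section}

\section{QFB structures and local models}\label{s.model}

We follow the conventions of \cite[\S~1]{KR1}. Let $(M,\phi)$ be a compact manifold with fibered corners. Its boundary fiber bundles $\phi_i:H_i\to S_i$, $1\le i\le\ell$, are numbered so that $H_j<H_i$ implies $j<i$. Fix a compatible total boundary defining function $v\le1$, with $v=1$ if $M$ is closed, and set $r=1/v$ and $t=\log r$. The QFB vector fields are the smooth vector fields $\xi$ tangent to the fibers of each $\phi_i$ with $\xi v\in v^2C^\infty(M)$. They are the sections of a vector bundle over $M$, and a QFB metric is a metric on $X=M\setminus\partial M$ induced by a smooth metric on this bundle.

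Throughout, $g$ is a smooth metric quasi-isometric to a QFB metric. It is complete, $r$ is proper and $|dr|$ is bounded. Forms take values in a flat Hermitian bundle $E$, which is omitted from the notation.

From now on, $Z_i$ denotes the interior of a fiber of $\phi_i$. It is a QFB manifold of lower depth, whose bases have the dimensions $b_l-b_i-1$ for $H_l>H_i$. Its radial function is denoted by $\rho$ instead of $r$, and its stratified compactification by $\widehat Z_i$. The compact space $\hM$ is the union of $X$ and of the strata $\fs_i=S_i\setminus\partial S_i$. The only other geometric input is the following description, which is given in the review of QFB metrics in \cite{KR2} and rests on \cite[Corollary~A.6]{KR3}.

\begin{proposition}[\cite{KR2,KR3}]\label{p.model}
Let $x\in\fs_i$, $Z=Z_i$ and $b=b_i$. Then $x$ has a basis of neighborhoods in $\hM$ whose intersections with $X$ are of the form $B\times W$, where $B\cong(0,1)^b_y$ is a cube in $\fs_i$ and
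\[
W=\{(t,z)\in\bbR\times Z\;|\;t>\sigma(z)\},\qquad\sigma=\log\rho+\sigma_0,
\]
for a constant $\sigma_0\ge0$. On $B\times W$, the metric $g$ is quasi-isometric to $dr^2+r^2dy^2+g_Z$. The neighborhood itself is the product of $B$ with the cone over $\widehat Z$, with cone coordinate $u=t-\sigma\in(0,\infty]$ and tip at $u=\infty$. Two such charts at $\fs_i$ differ by a map of the form $(y,t,z)\mapsto(y',t,\psi_y(z))$.
\end{proposition}

Notice that $|d\sigma|\le C/\rho$ and that $r$ is comparable to $\rho$ where $u$ is bounded. Functions of the form $\chi_1(y)\chi_2(u)$, with $\chi_2$ constant for large $u$, therefore provide partitions of unity on $\hM$, subordinate to any finite open cover, whose members satisfy
\begin{equation}\label{e.cut}
|d\chi|\le C/r.
\end{equation}

For $a\in\bbR$ and a $q$-form $\omega$, set
\[
\|\omega\|_a=\|r^{a+q}\omega\|_{L^2}.
\]
For $U\subset\hM$ open, let $L^2_a(U)$ be the space of forms on $U\cap X$ for which this norm is finite. Let $C_a(U)$ be the complex of those $\omega\in L^2_a(U)$ with $d\omega\in L^2_a(U)$, and let $H^*_a(U)$ be its cohomology. For $U=\hM$ we write $C_a(X)$ and $H_a^*(X)$. These complexes increase as $a$ decreases, and they are preserved by functions satisfying \eqref{e.cut}. For $T\le\infty$, we set $U_T=U\cap X\cap\{t<T\}$, with the convention $X_\infty=X$.

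On $B\times W$, put
\[
\alpha=a+\frac{b+1}2.
\]
Since $|dt|$ and $|dy|$ are comparable to $1/r$, a component of $\omega$ having degree $p$ in the $Z$ directions is measured in $\|\omega\|_a^2$ with the weight $e^{2(\alpha+p)t}\,dt\,dy\,dz$, where $dz$ is the volume density of $g_Z$. Accordingly, for a $q$-form $\omega=\omega_0+dt\wedge\omega_1$ on $W$, we define
\begin{equation}\label{e.norm}
\|\omega\|_\alpha^2=\int_W\left(e^{2ct}|\omega_0|^2+e^{2(c-1)t}|\omega_1|^2\right)dt\,dz,\qquad c=\alpha+q,
\end{equation}
with corresponding spaces $L^2_\alpha(W)$, $C_\alpha(W)$ and $H^*_\alpha(W)$.

All our primitives come from one formula. Fix a nonnegative $\varphi\in C_c^\infty(0,1)$ of integral one. Consider an open subset of $\bbR_t\times Y$ whose fiber over each point of $Y$ is an interval containing $(\tau,\tau+1)$, where $\tau\in C^\infty(Y)$. Let $\pi$ be the projection onto $Y$ and set
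\[
P_\tau\omega=\int\varphi(u)\,(\omega_0+d\tau\wedge\omega_1)\big|_{t=\tau+u}\,du,\qquad
K_\tau\omega=\int\varphi(u)\int_{\tau+u}^t\omega_1\,dt'\,du.
\]
Then
\begin{equation}\label{e.hom}
dP_\tau=P_\tau d,\qquad P_\tau\pi^*=1,\qquad dK_\tau+K_\tau d=1-\pi^*P_\tau.
\end{equation}
This is a direct computation for smooth forms. By mollification, it extends to forms with $\omega$ and $d\omega$ in $L^2_{\rm loc}$.

Apply \eqref{e.hom} to each coordinate of $B$ in turn. The resulting operators affect neither $t$ nor the degree in $Z$, so they are bounded, uniformly in $T$. Hence $C_a(B\times W_T)$ is homotopy equivalent to $C_\alpha(W_T)$ by uniformly bounded operators. On $W_T$, we use $\tau=\sigma$ or $\tau=T-1$. Both choices are allowed over
\[
Z'=\{\sigma<T-1\}\subset Z,\quad\text{that is, on}\quad W'=\{(t,z)\in W_T\;|\;z\in Z'\}.
\]

\begin{lemma}\label{l.est}
Let $\omega\in L^2_\alpha(W_T)$ be a $q$-form of norm one, let $\mu$ be a $(q-1)$-form on $Z'$ and let $c=\alpha+q$. The following estimates hold on $W'$ and $Z'$, with $C$ independent of $T$.
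\begin{enumerate}
\item $\|P_\sigma\omega\|_\alpha\le C$.
\item If $c<1$, then $\|K_\sigma\omega\|_\alpha\le C$ and $\|\pi^*\mu\|_\alpha\le C\|\mu\|_\alpha$.
\item If $c>1$ and $T<\infty$, then $\|K_{T-1}\omega\|_\alpha\le C$, $\|P_{T-1}\omega\|_{L^2}\le Ce^{-cT}$ and $\|\pi^*\mu\|_\alpha\le Ce^{(c-1)T}\|\mu\|_{L^2}$.
\item If $c>1$, $T=\infty$ and $d\omega=0$, then $\omega=d\eta$ with $\eta=-\int_t^\infty\omega_1\,dt'$ and $\|\eta\|_\alpha\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bounds on $P_\sigma$ and $P_{T-1}$ follow from the Cauchy-Schwarz inequality. For $P_\sigma$ one uses that $|d\sigma|\le C/\rho$ and that $e^t$ is comparable to $\rho$ when $0<u<1$. The bounds on $\pi^*\mu$ follow by integrating $e^{2(c-1)t}$ over $(\sigma,T)$. Next,
\[
|K_\sigma\omega|\le\int_\sigma^{\max(t,\sigma+1)}|\omega_1|\,dt',\qquad|K_{T-1}\omega|\le\int_{\min(t,T-1)}^T|\omega_1|\,dt'.
\]
The bounds on these operators and on $\eta$ follow for each fixed $z$ from Hardy's inequality: convolution with $e^{-|c-1|t}1_{t>0}$, or with its reflection, is bounded on $L^2(\bbR)$. Finally, in case (4), let $T\to\infty$ in \eqref{e.hom} with $\tau=T-1$. Then $P_{T-1}\omega\to0$ and $K_{T-1}\omega\to\eta$ in $L^2_{\rm loc}$, so $\omega=d\eta$.
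\end{proof}

\section{Uniform estimates in weighted $L^2$ cohomology}\label{s.weight}

Say that $a$ is \textbf{regular} if $a+\frac{b_i+1}2\notin\bbZ$ for all $i$. In this case $\alpha\notin\bbZ$ in every local model. Moreover, $\alpha$ is regular for $Z_i$, because $\alpha+\frac{b_l-b_i}2=a+\frac{b_l+1}2$.

\begin{definition}\label{d.tame}
Fix $a$, and let $V\subset U$ be open subsets of $\hM$. The pair $(U,V)$ is \textbf{$q$-tame} if there are constants $N,C,T_0$ with the following property. For each $T\in[T_0,\infty]$, the space of closed $q$-forms in $L^2_a(U_T)$ has a subspace of codimension at most $N$, on which there is a linear map $\omega\mapsto\eta\in L^2_a(V_T)$ such that
\[
d\eta=\omega\ \text{ on }V_T,\qquad\|\eta\|_a\le C\|\omega\|_a.
\]
\end{definition}

For $q=0$, the conclusion means that $\omega$ vanishes on $V_T$. For $q<0$, it is empty.

\begin{theorem}\label{t.tame}
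If $a$ is regular, then $(\hM,\hM)$ is $q$-tame for every $q$.
\end{theorem}

We first record a consequence, since it is needed in the induction.

\begin{corollary}\label{c.flat}
For each $q$, there are constants $N,C,T_0$ such that for $T_0\le T<\infty$, every closed $q$-form $\omega$ in a subspace of codimension at most $N$ of the closed $L^2$ forms on $X_T$ has a primitive $\eta$ on $X_T$, linear in $\omega$, with $\|\eta\|_{L^2}\le Ce^T\|\omega\|_{L^2}$.
\end{corollary}
\begin{proof}
The weight $a=\frac14-q$ is regular, and
\[
\|\eta\|_{L^2}\le e^{3T/4}\|r^{-3/4}\eta\|_{L^2}\le Ce^{3T/4}\|r^{1/4}\omega\|_{L^2}\le Ce^T\|\omega\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.tame}]
We proceed by induction on the depth, so the theorem and Corollary~\ref{c.flat} may be used on every fiber $Z_i$. In depth zero there are no fibers and nothing is assumed.

\smallskip\noindent\textbf{Step 1: Local estimate.} We claim that every neighborhood $U$ of a point $x\in\hM$ contains a neighborhood $V$ of $x$ such that $(U,V)$ is $q$-tame. For $x\in X$, this follows from \eqref{e.hom} on a coordinate cube. For $x\in\fs_i$, we may assume that $U$ is the model $B\times W$, and we take $V=\{u>1\}$. Then $V_T\subset B\times W'$. After removing the factor $B$, it suffices to find a primitive on $W'$ of a closed $q$-form $\omega\in L^2_\alpha(W_T)$. By regularity, $c=\alpha+q\ne1$.

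If $c<1$, then $P_\sigma\omega$ is a closed form in $L^2_\alpha(Z')$, and $Z'$ is a sublevel set of $\rho$. By induction, after imposing a bounded number of linear conditions on $\omega$, we have $P_\sigma\omega=d\mu$ with $\|\mu\|_\alpha\le C\|\omega\|_\alpha$. By \eqref{e.hom} and Lemma~\ref{l.est}(2), we can take $\eta=K_\sigma\omega+\pi^*\mu$.

If $c>1$ and $T<\infty$, apply Corollary~\ref{c.flat} on $Z'$ to $P_{T-1}\omega$. After imposing a bounded number of linear conditions, we have $P_{T-1}\omega=d\mu$ with $\|\mu\|_{L^2}\le Ce^{(1-c)T}\|\omega\|_\alpha$. By Lemma~\ref{l.est}(3), we can take $\eta=K_{T-1}\omega+\pi^*\mu$. If $c>1$ and $T=\infty$, use Lemma~\ref{l.est}(4).

\smallskip\noindent\textbf{Step 2: Gluing.} We show by induction on $q$ that for every open set $U$, every compact set $Q\subset U$ has an open neighborhood $V\subset U$ such that $(U,V)$ is $q$-tame. The theorem is the case $Q=U=\hM$. By Step 1, $Q$ is a finite union of compact sets having this property. It thus suffices to treat $Q=Q_1\cup Q_2$, where $Q_\nu\subset V_\nu$ and $(U,V_\nu)$ is $q$-tame for $\nu=1,2$.

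By the statement for $q-1$, the set $Q_1\cap Q_2$ has a neighborhood $V_{12}$ such that $(V_1\cap V_2,V_{12})$ is $(q-1)$-tame. The compact sets $Q_1\setminus V_{12}$ and $Q_2\setminus V_{12}$ are disjoint. Separating them, we find open sets $V_\nu'$ with $Q_\nu\subset V_\nu'\subset V_\nu$ and $V_1'\cap V_2'\subset V_{12}$. Choose $\chi_\nu$ supported in $V_\nu'$ and satisfying \eqref{e.cut}, with $\chi_1+\chi_2=1$ on a neighborhood $V$ of $Q$.

After imposing a bounded number of linear conditions on a closed form $\omega\in L^2_a(U_T)$, we have $\omega=d\eta_\nu$ on $(V_\nu)_T$ and $\eta_1-\eta_2=d\xi$ on $(V_{12})_T$. The forms $\eta_\nu$ and $\xi$ are linear in $\omega$, with norms at most $C\|\omega\|_a$. On $V$, the form $d\chi_1=-d\chi_2$ is supported in $V_{12}$, so
\[
\eta=\chi_1\eta_1+\chi_2\eta_2+d\chi_1\wedge\xi
\]
is defined on $V_T$ and satisfies $d\eta=\omega$. By \eqref{e.cut}, $\|\eta\|_a\le C\|\omega\|_a$.
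\end{proof}

\begin{corollary}\label{c.fred}
If $a$ is regular, then $H^*_a(X)$ is finite dimensional and the operator of Theorem~\ref{T2} is Fredholm.
\end{corollary}
\begin{proof}
The first assertion is Theorem~\ref{t.tame} for $T=\infty$. Multiplication of $q$-forms by $r^{a+q}$ identifies $C_a(X)$ with the Hilbert complex on $L^2$ whose differential is
\[
d_a=r\,d-(a+q)\,dr\wedge{}=v^{-\frac12}d\,v^{-\frac12}-A_a.
\]
For a Hilbert complex with finite dimensional cohomology, $d_a+d_a^*$ is self-adjoint and Fredholm \cite[Theorem~2.4]{BL}. As a differential operator, it is elliptic, and its principal symbol has the norm given by the complete metric $r^{-2}g$. It is therefore essentially self-adjoint on compactly supported forms, so its domain is the maximal one.
\end{proof}

Some weights must be excluded: on $\bbR^n$ with $a=-\frac n2$, the range of $d$ on functions is not closed.

\section{Finiteness and a criterion for decay}\label{s.harm}

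Since $g$ is complete, $L^2$ harmonic forms are closed and coclosed. Moreover, the closed $L^2$ forms are the orthogonal sum of $\cH^*(X)$ and the closure of $dC_c^\infty$. Thus $\cH^*(X)$ is the reduced $L^2$ cohomology. Let $\chi_T$ be a function of $t-T$ with values in $[0,1]$, equal to $1$ for $t\le T-1$ and supported in $t<T$. It satisfies \eqref{e.cut} uniformly in $T$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $N$ be as in Corollary~\ref{c.flat}, and suppose that $\cH^q(X)$ has a subspace $\mathcal V$ of dimension $N+1$. For each large $T$, there is a form $\omega\in\mathcal V$ of norm one with $\omega=d\eta$ on $X_T$ and $\|\eta\|_{L^2}\le Ce^T$. Since $\delta\omega=0$,
\[
\int\chi_T|\omega|^2=-\langle d\chi_T\wedge\eta,\omega\rangle\le C\|\omega\|_{L^2(t>T-1)}.
\]
As $T\to\infty$, the left side tends to $1$ and the right side tends to $0$, uniformly on the unit sphere of $\mathcal V$. This contradiction shows that $\dim\cH^q(X)\le N$.
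\end{proof}

The weight for which $q$-forms are measured in $L^2$ is $a=-q$. Inserting $\chi_T$ and letting $T\to\infty$ shows that
\begin{equation}\label{e.ibp}
\langle d\eta,\xi\rangle=\langle\eta,\delta\xi\rangle\quad\text{if}\quad\eta/r,\ d\eta,\ \xi,\ r\delta\xi\in L^2.
\end{equation}
In particular, $dC^{q-1}_{-q}(X)$ is orthogonal to $\cH^q(X)$.

\begin{proposition}\label{p.decay}
If $H^q_{-q}(X)$ is finite dimensional, then orthogonal projection identifies it with $\cH^q(X)$. If $H^{q+1}_{-q}(X)$ is also finite dimensional, then $\cH^q(X)\subset v^\epsilon L^2$ for some $\epsilon>0$.
\end{proposition}
\begin{proof}
By the open mapping theorem, finite dimensional cohomology forces the range of $d$ in that degree to be closed. Thus $dC^{q-1}_{-q}(X)$ is closed in $L^2$. It contains $dC_c^\infty$ and is orthogonal to $\cH^q(X)$, which proves the first claim.

For the second, let $\xi$ be a $q$-form with $\xi$, $r\,d\xi$ and $r\,\delta\xi$ in $L^2$. Write $\xi=h+d\eta+\xi^\perp$, with $h$ harmonic and $\xi^\perp$ orthogonal to the closed forms. Since both ranges are closed, $\|\xi^\perp\|\le C\|r\,d\xi\|$ and we can arrange that $\|\eta/r\|\le C\|d\eta\|$. Then \eqref{e.ibp} gives $\|d\eta\|\le C\|r\,\delta\xi\|$. By Theorem~\ref{T1}, there is a compact set $Q$ such that $\|h\|\le2\|h\|_{L^2(Q)}$ for all $h\in\cH^q(X)$. Altogether,
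\[
\|\xi\|\le C\left(\|r\,d\xi\|+\|r\,\delta\xi\|+\|\xi\|_{L^2(Q)}\right).
\]
Apply this to $\xi=w\omega$, where $\omega\in\cH^q(X)$ and $w=\min(r,n)^\epsilon$. Since $r|dw|\le C\epsilon w$, the first two terms on the right can be absorbed when $\epsilon$ is small, independently of $n$. Letting $n\to\infty$ gives $r^\epsilon\omega\in L^2$.
\end{proof}

If all the $b_i$ are even, every integer is regular. Corollary~\ref{c.fred} and Proposition~\ref{p.decay} then give the last assertion of Theorem~\ref{T4}.

\section{A harmonic form without polynomial decay}\label{s.ex}

We now prove Theorem~\ref{T3}. Write $\langle x\rangle=\sqrt{1+x^2}$ and let $\Sigma$ be the cylinder $\bbR\times\bbS^1$ with the asymptotically conical metric $dx^2+\langle x\rangle^2d\vartheta^2$. Cartesian products of QFB metrics are QFB \cite[Theorem~6.6]{KR3}. In particular, $\bbR^2\times\Sigma\times\Sigma=\bbR^4_x\times\mathbb T^2$ is a QAC manifold of depth $3$ with metric
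\[
|dx|^2+\langle x_3\rangle^2d\vartheta_3^2+\langle x_4\rangle^2d\vartheta_4^2,
\]
and $r$ is comparable to $|x|$ at infinity. Let $X=\bbR\times\bbS^3\times\mathbb T^2$, with a metric for which both ends are isometric to the region $|x|\ge1$ of this product. It is again QAC of depth $3$. Let $\Theta\in H^3(X)$ be the class pulled back from $\bbS^3$ that has integral $2\pi$ on $\bbS^3$.

\begin{lemma}\label{l.up}
The class $\Theta$ has a smooth representative in $L^2$.
\end{lemma}
\begin{proof}
Let $(\varrho,\vartheta)$ be polar coordinates in the $(x_1,x_2)$ plane. Let $f\in C^\infty(\bbR)$ be equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$. For $\varrho>2$, set
\[
f_j=f\left(\frac{\arsinh x_j}{\log\varrho}\right),\qquad\beta=d\vartheta\wedge df_3\wedge df_4.
\]
On the support of $\beta$ we have $|x_3|,|x_4|\le\sqrt\varrho$. Hence $\beta$ extends by zero to a smooth closed form on $\{|x|>R_0\}$ for $R_0$ large. On a large sphere $|x|=R$, the region $|x_3|,|x_4|\le\sqrt R$ is the product of a circle and a square, and $(\vartheta,f_3,f_4)$ maps it to $\bbS^1\times[0,1]^2$ with degree $\pm1$. So $\beta$ or $-\beta$ represents $\Theta$ near infinity on each end. Correcting any representative of $\Theta$ by an exact form, we obtain one that equals $\pm\beta$ outside a compact set.

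On the support of $\beta$ we have $|df_j|\le C/(\langle x_j\rangle\log\varrho)$. Therefore
\[
\int|\beta|^2\le C\int_2^\infty\frac1{\varrho\log^4\varrho}\left(\int_{|x|\le\sqrt\varrho}\frac{dx}{\langle x\rangle}\right)^2d\varrho\le C\int_2^\infty\frac{d\varrho}{\varrho\log^2\varrho}<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{l.low}
There is $c_0>0$ such that every smooth representative $\omega$ of $\Theta$ satisfies $\int_{|x|>R}|\omega|^2\ge c_0/\log R$ for $R\ge2$.
\end{lemma}
\begin{proof}
The volume density on an end is $m\,dx\,d\vartheta_3\,d\vartheta_4$ with $m=\langle x_3\rangle\langle x_4\rangle$. Fix a point of $\mathbb T^2$ and let $dA$ be the area measure of the sphere $|x|=R$. Its push-forward to the disc in the $(x_3,x_4)$ plane is $2\pi R\,dx_3\,dx_4$, so $\int m^{-1}dA\le CR\log^2R$. By the Cauchy-Schwarz inequality,
\[
(2\pi)^2\le\left(\int|\omega|\,dA\right)^2\le CR\log^2R\int|\omega|^2m\,dA.
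\]
Divide by $R\log^2R$ and integrate over $\mathbb T^2$ and over the radius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Take any metric in the quasi-isometry class. The harmonic projection $\omega$ of the form in Lemma~\ref{l.up} differs from it by an $L^2$ limit of exact forms. Pairing with compactly supported closed forms shows that $\omega$ still represents $\Theta$. Lemma~\ref{l.low} is unaffected by a quasi-isometry, apart from the value of $c_0$. So a multiple of $\omega$ has the stated property. A form in $v^\epsilon L^2$ would instead satisfy $\int_{r>R}|\omega|^2\le CR^{-2\epsilon}$.
\end{proof}

\section{Critical weights and the Hodge theorem}\label{s.hodge}

We begin with the flat bundles $\cL_i^p$. The maps $\psi_y$ of Proposition~\ref{p.model} are quasi-isometries of $Z=Z_i$, so they act on the reduced cohomology $\cH^p(Z)$. Since a change of chart is a quasi-isometry between the model metrics, the derivative of $\psi_y$ in $y$ has length at most $C\rho$. By Cartan's formula, for a closed $L^2$ form $\gamma$, the forms $\psi_y^*\gamma$ differ by elements of $dC^{p-1}_{-p}(Z)$. By \eqref{e.ibp}, the action on $\cH^p(Z)$ is thus locally constant in $y$. These are the transition matrices of $\cL_i^p$. We set $\cL_i^p=0$ if $p$ is not a nonnegative integer.

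We use Deligne's construction of intersection cohomology \cite{GM,BBD}. Given an integer $\fp(\fs)$ for each singular stratum $\fs$, a local system on the regular part is extended across the strata one at a time, by $\cF\mapsto\tau_{\le\fp(\fs)}\bR\iota_*\cF$. Here $\iota$ is the inclusion of the complement of $\fs$, and truncation is performed only along $\fs$. The hypercohomology of the result is $\IH^*_\fp$. The stalk cohomology of $\bR\iota_*\cF$ along $\fs$ is the intersection cohomology of the link. When $\fp(\fs)$ is the integer part of half the dimension of the link, we write $\IC$ for the complex and $\IH^*$ for its hypercohomology.

Let $\cC_a$ be the complex of sheaves on $\hM$ whose sections are locally in $C_a$. It is fine by \eqref{e.cut}, it resolves $E$ on $X$, and its hypercohomology is $H^*_a(X)$. For the local computation at a critical weight, we need the vector space
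\[
\cJ=L^2(\bbR_+)\big/\{\Phi'\;|\;\Phi,\Phi'\in L^2(\bbR_+)\}.
\]
For $\epsilon>0$, every $f\in e^{-\epsilon t}L^2(\bbR_+)$ is zero in $\cJ$, as one sees by taking $\Phi=-\int_t^\infty f$.

\begin{definition}\label{d.nonres}
A fiber $Z$ is \textbf{non-resonant} if the orthogonal projection $H^q_{c-q}(Z)\to\cH^q(Z)$ is injective for all $q$ and all $c\in[0,1]$.
\end{definition}

By Theorem~\ref{T1} and the cases $c=0,1$, Proposition~\ref{p.decay} applies to such a fiber in every degree.

\begin{lemma}\label{l.local}
Suppose that $Z$ is non-resonant, and let $c=\alpha+q$.
\begin{enumerate}
\item If $c<0$, then $P_\sigma:H^q_\alpha(W)\to H^q_\alpha(Z)$ is an isomorphism with inverse $\pi^*$.
\item If $c\ge0$ and $c\ne1$, then $H^q_\alpha(W)=0$.
\item If $c=1$, then $\gamma\otimes f\mapsto f(t)\,dt\wedge\gamma$, for closed $L^2$ forms $\gamma$ on $Z$, induces an isomorphism $\cH^{q-1}(Z)\otimes\cJ\to H^q_\alpha(W)$.
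\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) and the case $c>1$ follow from \eqref{e.hom} and Lemma~\ref{l.est}. For the remaining cases, let $\chi=\chi(u)$ be equal to $0$ for $u\le1$ and to $1$ for $u\ge2$. For fixed $t$, it is a compactly supported function on $Z$ with $|d_Z\chi|\le Ce^{-t}$. Norms and inner products of forms at time $t$ are taken in $L^2(\{\sigma<t\})$.

Suppose that $0\le c<1$ and let $\omega\in C^q_\alpha(W)$ be closed. With $\gamma=P_\sigma\omega$, formula \eqref{e.hom} gives $\gamma=\omega_0(t)-d_ZK_\sigma\omega(t)$ for almost every $t$. Hence, for $h\in\cH^q(Z)$,
\[
|\langle\gamma,\chi h\rangle|\le C\left(\|\omega_0(t)\|+e^{-t}\|K_\sigma\omega(t)\|\right).
\]
The right side is in $L^2(dt)$ by \eqref{e.norm} and Lemma~\ref{l.est}(2), since $c\ge0$. The left side tends to $|\langle\gamma,h\rangle|$, which must therefore vanish. By non-resonance, $\gamma=d\mu$ with $\mu\in C_\alpha(Z)$. So $\omega=d(K_\sigma\omega+\pi^*\mu)$ is exact.

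Now let $c=1$ and $p=q-1$, so that $\alpha=-p$. The map in (3) is well defined. Indeed, if $\gamma=d\nu$ with $\nu/\rho\in L^2$, then $f\,dt\wedge\gamma=-d(f\,dt\wedge\nu)$, and $f\,dt\wedge\nu\in L^2_\alpha(W)$ because $e^{-t}\le1/\rho$ on $W$. If $f=\Phi'$, then $f\,dt\wedge\gamma=d(\Phi\gamma)$.

\emph{Surjectivity.} Let $\omega\in C^q_\alpha(W)$ be closed. The previous argument with weight $\alpha-\frac12$ shows that $P_\sigma\omega$ is orthogonal to $\cH^q(Z)$. By non-resonance with $c=1$, we have $P_\sigma\omega=d\mu$ with $\mu\in L^2$. The primitive $\eta=K_\sigma\omega+\pi^*\mu$ has no $dt$ component and has finite norm on $\{u<2\}$. Thus $(1-\chi)\eta\in C_\alpha(W)$, and we may replace $\eta$ by $\chi\eta$ and $\omega$ by $d(\chi\eta)$. Extend both by zero to $\bbR_+\times Z$. Then $\eta(t)\in L^2(Z)$, and
\[
\partial_t\eta=\omega_1\in L^2(\bbR_+\times Z),\qquad\rho\,d_Z\eta=\rho\,\omega_0\in L^2(\bbR_+\times Z).
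\]
Let $\Pi$ be the orthogonal projection in $L^2(Z)$ onto the complement of the closed forms. Since $d$ has closed range in $C_{-p}(Z)$, we have $\|\Pi\eta(t)\|\le C\|\rho\,\omega_0(t)\|$. So $\Pi\eta\in C^p_\alpha(W)$, and
\[
\omega-d(\Pi\eta)=dt\wedge(1-\Pi)\omega_1.
\]
Using closed range again, write $(1-\Pi)\omega_1(t)=h(t)+d_Z\nu(t)$ by means of bounded linear operators, with $h(t)\in\cH^p(Z)$ and $\|\nu(t)/\rho\|\le C\|\omega_1(t)\|$. As above, $dt\wedge d_Z\nu$ is exact in $C_\alpha(W)$. Hence $\omega$ is cohomologous to $dt\wedge h(t)$, where $h\in L^2(\bbR_+)\otimes\cH^p(Z)$.

\emph{Injectivity.} Suppose that $dt\wedge h(t)=d\eta$ with $\eta=\eta_0+dt\wedge\eta_1\in C^p_\alpha(W)$, so that $h=\partial_t\eta_0-d_Z\eta_1$. For $h'\in\cH^p(Z)$, the function $\Phi(t)=\langle\eta_0(t),\chi h'\rangle$ is in $L^2(\bbR_+)$. Differentiating it and integrating by parts on $Z$ gives
\[
\left|\Phi'(t)-\langle h(t),h'\rangle_{L^2(Z)}\right|\le C\left(\|h(t)\|_{L^2(Z)}+\|\eta_0(t)\|+e^{-t}\|\eta_1(t)\|\right)\|h'\|_{L^2(\sigma>t-2)}.
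\]
The first factor on the right is in $L^2(dt)$. The second is $O(e^{-\epsilon t})$ by Proposition~\ref{p.decay}. Thus $\langle h,h'\rangle$ is zero in $\cJ$ for every $h'$.
\end{proof}

\begin{lemma}\label{l.split}
Let $\fs$ be a closed subset of a space, $\iota$ the inclusion of its complement, $\cF$ a bounded complex of sheaves and $n\in\bbR$. Suppose that along $\fs$, the map $H^m(\cF)\to\bR^m\iota_*\iota^*\cF$ is bijective for $m<n$, its target vanishes for $m=n$ and its source vanishes for $m>n$. Then
\[
\cF\simeq\tau_{<n}\bR\iota_*\iota^*\cF\ \oplus\ H^n(\cF)|_\fs[-n],
\]
where the truncation is along $\fs$, and the last term is zero if $n\notin\bbZ$.
\end{lemma}
\begin{proof}
Since $\cF\simeq\tau_{\le n}\cF$, adjunction gives a morphism from $\cF$ to $\tau_{\le n}\bR\iota_*\iota^*\cF\simeq\tau_{<n}\bR\iota_*\iota^*\cF$. Restriction to $\fs$ followed by projection onto the top cohomology gives a morphism to the second summand. Together they induce an isomorphism on every stalk.
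\end{proof}

For $a\in\bbR$, we denote by $a^\pm$ any numbers such that $a^-<a<a^+$ and $[a^-,a^+]\setminus\{a\}$ is disjoint from $\frac12\bbZ$. We also set $p_i=-a-\frac{b_i+1}2$.

\begin{theorem}\label{t.jump}
Suppose that \eqref{W} holds. Then for every $a\in\bbR$,
\begin{align}
\cF_0:=\cC_{a^-}/\cC_{a^+}&\simeq\bigoplus_i\IC(\hS_i;\cL_i^{p_i})[-p_i],\label{e.j0}\\
\cF_1:=\cC_a/\cC_{a^+}&\simeq\bigoplus_i\IC(\hS_i;\cL_i^{p_i}\otimes\cJ)[-p_i-1].\label{e.j1}
\end{align}
If $a$ is regular, $\cC_a$ is the Deligne extension of $E$ for the perversity $\fp(\fs_i)=\lfloor p_i\rfloor$.
\end{theorem}
\begin{proof}
We prove these statements for all $a$ at once on the open sets $\cU_j=X\cup\bigcup_{i\ge j}\fs_i$, by descending induction on $j$. On $\cU_{\ell+1}=X$, both quotients vanish and $\cC_a$ resolves $E$. Suppose that the statements hold on $\cU_{j+1}$. Let $\iota:\cU_{j+1}\to\cU_j$ be the inclusion, let $x\in\fs_j$ and $Z=Z_j$, and set $\alpha=-p_j$, with $\alpha^\pm$ corresponding to $a^\pm$.

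\smallskip\noindent\textbf{Step 1: Cohomology of the link.} Since $\cC_a$ is fine, the stalk of $\bR\iota_*\iota^*\cC_a$ at $x$ is computed by forms on $B\times W$ having finite norm whenever $(y,u)$ is restricted to a compact set. On such sets, $K_\sigma$ and $\pi^*$ are bounded for every weight. By \eqref{e.hom}, $P_\sigma$ therefore identifies the stalk cohomology with $H^*_\alpha(Z)$. For $e\in\{0,1\}$, let $\Lambda_e^m$ be the stalk of $\bR^m\iota_*\iota^*\cF_e$ at $x$. We obtain long exact sequences
\begin{equation}\label{e.link}
\begin{gathered}
\cdots\to\Lambda_0^{m-1}\to H^m_{\alpha^+}(Z)\to H^m_{\alpha^-}(Z)\to\Lambda_0^m\to\cdots,\\
\cdots\to\Lambda_1^{m-1}\to H^m_{\alpha^+}(Z)\to H^m_\alpha(Z)\to\Lambda_1^m\to\cdots.
\end{gathered}
\end{equation}
By induction, $\Lambda_e^m$ is the sum over $H_i>H_j$ of the groups $\IH^s(\hF_{ji};\cL_i^{p_i})$, tensored with $\cJ$ if $e=1$, where $s=m-e-p_i$. Here we use that cohomology on a compact space commutes with direct sums. Since $\dim\hF_{ji}=b_i-b_j-1$, we have $2s-\dim\hF_{ji}=2(m+\alpha-e)+1$. So \eqref{W} implies that
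\begin{equation}\label{e.van}
\Lambda_e^m=0\quad\text{if}\quad e-1\le m+\alpha\le e.
\end{equation}

\smallskip\noindent\textbf{Step 2: The fiber is non-resonant.} If $0\le m+\alpha\le1$, then $\Lambda_0^{m-1}=\Lambda_1^m=0$. By \eqref{e.link}, the natural maps satisfy
\begin{equation}\label{e.inj}
H^m_{\alpha^+}(Z)\xrightarrow{\ \cong\ }H^m_\alpha(Z)\hookrightarrow H^m_{\alpha^-}(Z).
\end{equation}
As $a$ is arbitrary, a composition of finitely many such maps shows that $H^m_{c-m}(Z)\to H^m_{-m}(Z)$ is injective for all $c\in[0,1]$. When $m+\alpha=0$, the first group in \eqref{e.inj} is finite dimensional by Corollary~\ref{c.fred}, and the second map is onto because $\Lambda_0^m=0$. By Proposition~\ref{p.decay}, all three groups are then isomorphic to $\cH^m(Z)$. In particular, $Z$ is non-resonant.

\smallskip\noindent\textbf{Step 3: The stalks.} Write $p=p_j$. Lemma~\ref{l.local} now gives the stalk cohomology of $\cC_{a^+}$, $\cC_a$ and $\cC_{a^-}$ at $x$. In degrees $m<p$, it maps isomorphically onto $H^m_{\alpha^+}(Z)$, $H^m_\alpha(Z)$ and $H^m_{\alpha^-}(Z)$ respectively. In degrees $m\ge p$ it vanishes, with two exceptions when $p\in\bbZ$:
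\[
H^p(\cC_{a^-})_x=\cH^p(Z),\qquad H^{p+1}(\cC_a)_x=\cH^p(Z)\otimes\cJ.
\]
This already proves the statement about regular weights on $\cU_j$.

The exceptional classes are represented by $\pi^*\gamma$ and $f(t)\,dt\wedge\gamma$, with $\gamma$ a closed $L^2$ form on $Z$. A change of chart preserves $t$. Followed by the removal of the factor $B$, it replaces $\gamma$ by an average over $y$ of the forms $\psi_y^*\gamma$. So along $\fs_j$, these two cohomology sheaves are $\cL_j^p$ and $\cL_j^p\otimes\cJ$.

\smallskip\noindent\textbf{Step 4: The splitting.} Consider the map $H^m(\cF_e)_x\to\Lambda_e^m$. For $m<p-1$, it is bijective by the five lemma. For $p-1\le m<p$, both sides are the cokernel of the middle map of \eqref{e.link} in degree $m$. For the source, this is because $H^{m+1}(\cC_{a^+})_x=0$. For the target, it is because of the injectivity in \eqref{e.inj} in degree $m+1$. For $m\ge p$, the source vanishes unless $m=p+e$, and the target vanishes for $p\le m\le p+e$ by \eqref{e.van}.

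Lemma~\ref{l.split} therefore applies to $\cF_e$ with $n=p+e$. Its second summand is the term $i=j$ of \eqref{e.j0} or \eqref{e.j1}. In its first summand, the complex $\IC(\hS_i;\cdot)$ for $H_i>H_j$ is extended across $\fs_j$ by keeping the degrees $s$ with $s+p_i<p_j$, that is, $2s\le\dim\hF_{ji}$. This is the Deligne extension, and the induction is complete.
\end{proof}

Set $G_a^m=\bigoplus_i\IH^{m-p_i}(\hS_i;\cL_i^{p_i})$. Under \eqref{W}, Theorem~\ref{t.jump} gives exact sequences
\begin{equation}\label{e.glob}
G_a^{m-1}\to H^m_{a^+}(X)\to H^m_{a^-}(X)\to G_a^m,\qquad H^m_{a^+}(X)\to H^m_a(X)\to G_a^{m-1}\otimes\cJ.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T4}]
Take $a=-q$ and $a^\pm=a\pm\frac14$. The groups $G_a^{q-1}$ and $G_a^q$ involve the degrees $s=\frac{b_i\mp1}2$, so they vanish by \eqref{O}. By \eqref{e.glob}, the natural maps
\[
H^q_{a^+}(X)\to H^q_a(X)\to H^q_{a^-}(X)
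\]
are isomorphisms and $H^{q+1}_{a^+}(X)\to H^{q+1}_a(X)$ is onto. By Corollary~\ref{c.fred}, both $H^q_{-q}(X)$ and $H^{q+1}_{-q}(X)$ are finite dimensional. Proposition~\ref{p.decay} gives the decay and identifies $\cH^q(X)$ with $H^q_{a^-}(X)$. By Theorem~\ref{t.jump}, this is $\IH^q_\fp(\hM)$ with $\fp(\fs_i)=\lfloor q-\frac{b_i+1}2\rfloor$.
\end{proof}

\begin{corollary}\label{c.top}
Suppose that \eqref{W} and \eqref{O} hold.
\begin{enumerate}
\item If $\IH^s(\hS_i;\cL_i^{q-s})=0$ for all $i$ and all $s>\frac{b_i+1}2$, then $\dim\cH^q(X)\le\dim H^q_c(X)$.
\item If these groups vanish for all $i$ and all $s$, then $H^q_c(X)\to H^q(X)$ is onto.
\item If every $\cL_i$ is zero, then $\cH^*(X)\cong H^*(X)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{t.jump}, for regular $a$, the group $H^*_a(X)$ is $H^*_c(X)$ when $a\gg0$ and $H^*(X)$ when $a\ll0$. The group $\IH^s(\hS_i;\cL_i^{q-s})$ is a summand of $G_a^q$ for $a=-q+s-\frac{b_i+1}2$, and all summands arise in this way. Decrease $a$, applying the first sequence of \eqref{e.glob} at each half-integer, and recall that $\cH^q(X)\cong H^q_{-q+1/4}(X)$.
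\end{proof}

\section{Results for monopole moduli spaces}\label{s.sen}

Let $\cM_k$ be the moduli space of framed $\operatorname{SU}(2)$ monopoles of charge $k$ on $\bbR^3$, modulo translations. By \cite{AH}, it is isometric to $(\bbS^1\times\tM_k)/\bbZ_k$, where $\tM_k$ is a complete, simply connected hyperK\"ahler manifold of dimension $4k-4$. The generator of $\pi_1(\cM_k)=\bbZ$ rotates $\bbS^1$ through $2\pi/k$ and acts on $\tM_k$ by a generator of $\bbZ_k$. For $\zeta\in\operatorname{U}(1)$, we indicate by a subscript the $\zeta$-eigenspace of this generator, which is zero unless $\zeta^k=1$. The Sen conjecture \cite{Sen,SS} states that
\[
\cH^q(\tM_k)_\zeta\cong\begin{cases}\bbC,&\text{if $\zeta$ has order $k$ and }q=2k-2,\\0,&\text{otherwise.}\end{cases}
\]
Let $L_\zeta\to\cM_k$ be the flat line bundle with holonomy $\zeta$. Separation of variables gives
\begin{equation}\label{e.twist}
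\cH^*(\cM_k;L_\zeta)\cong H^*(\bbS^1)\otimes\cH^*(\tM_k)_\zeta,
\end{equation}
and the same formula holds for $H^*$ and for $H_c^*$. We need the following computation.

\begin{theorem}[Segal-Selby \cite{SS}]\label{t.ss}
If $\zeta$ has order $m$ and $k=mn$, then $H^*(\tM_k)_\zeta$ is one dimensional and lies in degree $2k-2n$.
\end{theorem}

By Poincar\'e duality, $H^*_c(\tM_k)_\zeta$ then lies in degree $2k+2n-4$. From the cluster description of monopoles at infinity in \cite{FKS,SS}, we use only the following.

\begin{assumption}\label{a.fks}
For each $k\ge2$, the metric of $\cM_k$ is quasi-isometric to a QFB metric whose boundary hypersurfaces are indexed by the partitions $\lambda=(k_1,\dots,k_n)$ of $k$ with $n\ge2$, in such a way that:
\begin{enumerate}
\item the fiber $Z_\lambda$ is quasi-isometric to $\cM_{k_1}\times\dots\times\cM_{k_n}$, and its inclusion induces the sum $\bbZ^n\to\bbZ$ on fundamental groups;
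\item if $k_1=\dots=k_n$, then $\hS_\lambda$ is the quotient by the symmetric group $\Sigma_n$ of the unit sphere $\bbS^{3n-4}$ of $(\bbR^3)^n/\bbR^3$, stratified by the diagonals.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{l.sphere}
Let $\hS=\bbS^{3n-4}/\Sigma_n$ with $n\ge2$. Every flat bundle $\cL$ of finite rank on its regular part comes from a representation $V$ of $\Sigma_n$. It satisfies the vanishing required in \eqref{W} and \eqref{O}, and
\[
\IH^s(\hS;\cL)=\left(H^s(\bbS^{3n-4})\otimes V\right)^{\Sigma_n}.
\]
\end{lemma}
\begin{proof}
The diagonals have codimension at least $3$. Their complement in the sphere is therefore simply connected, and $\Sigma_n$ acts freely on it. This gives $V$. Let $\mathcal V$ be the $\Sigma_n$-invariant part of the push-forward to $\hS$ of the constant sheaf $V$. The link of a singular stratum is $\bbS^f/\Gamma$, where $\Gamma$ is the stabilizer and $f\in\{2,5,8,\dots\}$. Along this stratum, the stalk of $\bR^s\iota_*\iota^*\mathcal V$ is $(H^s(\bbS^f)\otimes V)^\Gamma$. It equals the stalk of $\mathcal V$ for $s=0$ and vanishes for $0<s<f$. By induction on the strata, $\mathcal V$ is the Deligne extension of $\cL$. This gives the formula. Since $f\ge2$ and $3n-4\ge2$, the degrees in \eqref{W} and \eqref{O} lie strictly between $0$ and the dimension of the relevant sphere.
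\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
We proceed by induction on $k$. For $k=1$, the space $\tM_1$ is a point. Let $k\ge2$, let $\zeta$ have order $m$ with $k=mn$, and take $X=\cM_k$ and $E=L_\zeta$. By Assumption~\ref{a.fks} and the K\"unneth formula for $L^2$ harmonic forms, the fiber of $\cL_\lambda$ is
\[
\bigotimes_i\cH^*(\cM_{k_i};L_\zeta).
\]
By \eqref{e.twist} and the induction hypothesis, the $i$-th factor is zero unless $k_i=m$. In that case it is one dimensional in the degrees $2m-2$ and $2m-1$, and zero in the others. Thus $\cL_\lambda=0$ unless $\lambda=(m,\dots,m)$.

If $n=1$, no such partition occurs. By Corollary~\ref{c.top}(3) and \eqref{e.twist}, the spaces $\cH^q(\tM_k)_\zeta$ and $H^q(\tM_k)_\zeta$ have the same dimension for every $q$. The claim follows from Theorem~\ref{t.ss}.

Suppose now that $n\ge2$. Let $\hS$ and $\cL$ belong to $\lambda=(m,\dots,m)$, and set $b=3n-4$. Conditions \eqref{W} and \eqref{O} hold by Lemma~\ref{l.sphere}. Moreover, $\cL^p=0$ for $p<2k-2n$, and $\cL^{2k-2n}$ has rank one. We claim that
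\begin{equation}\label{e.claim}
\IH^s(\hS;\cL^{q-s})=0\quad\text{for }q\le2k-2\text{ and }s>\frac{b+1}2.
\end{equation}
By Lemma~\ref{l.sphere}, only $s=b$ can contribute. In that case
\[
q-s\le(2k-2n)+(2-n).
\]
This proves the claim, except when $n=2$, $s=2$ and $q-s=2k-4$.

In this remaining case, $\hS=\bbR\mathbb P^2$ and $\cL^{2k-4}$ comes from a character $V$ of $\Sigma_2$. By Theorem~\ref{t.ss} and \eqref{e.twist}, we have $H^{2k-4}(X)\ne0$ and $H_c^{2k-4}(X)=0$. By Corollary~\ref{c.top}(2), the group $\IH^s(\hS;\cL^{2k-4-s})$ is nonzero for some $s$. Since $\cL^p=0$ for $p<2k-4$, this forces $s=0$, so $V$ is the trivial character. The antipodal map acts by $-1$ on $H^2(\bbS^2)$. Hence $\IH^2(\hS;\cL^{2k-4})=0$, which completes the proof of \eqref{e.claim}.

For $q\le2k-2$, we have $q<2k+2n-4$, so $H^q_c(X)=0$. By \eqref{e.claim} and Corollary~\ref{c.top}(1), $\cH^q(X)=0$. Thus $\cH^q(\tM_k)_\zeta=0$ for $q\le2k-2$. The complex linear Hodge star of $\tM_k$ commutes with the action of $\bbZ_k$ and exchanges the degrees $q$ and $4k-4-q$. Therefore $\cH^*(\tM_k)_\zeta=0$ in all degrees, as predicted.
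\end{proof}

\end{document}
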